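\documentclass[reqno,11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}

\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{ques}{Question}
\numberwithin{equation}{section}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\newcommand{\vis}{\mathrm{vis}}
\newcommand{\PS}{\mathrm{PS}}
\newcommand{\bF}{\mathbf F}
\newcommand{\bG}{\mathbf G}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\newcommand{\eps}{\varepsilon}
\newcommand{\tS}{\widetilde\Sigma}

\title[Harmonic measure for negatively curved 3-manifolds]
{Singularity of harmonic measure\\ for negatively curved 3-manifolds\\ with a loxodromic geodesic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Sullivan's conjecture on harmonic measure for all compact negatively
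curved 3-manifolds having at least one closed geodesic with a nonreal Floquet
multiplier. That is, unless the curvature is constant, the harmonic measure at
infinity is singular with respect to both the visual measure and the
Patterson--Sullivan measure. No pinching is assumed. If singularity fails, then
a pairing between stable and unstable leaves equals a flux integral of two
harmonic functions. We reach a contradiction by estimating the approximate rank
of this pairing, from above by elliptic theory and from below by showing that
the slopes of stable leaves satisfy no algebraic relation.
\end{abstract}

\maketitle

\addtocounter{section}{1}
\addcontentsline{toc}{section}{1. Introduction}

Let $(\Sigma,g)$ be a compact connected $C^\infty$ Riemannian manifold without
boundary, with negative sectional curvature. The sphere at infinity
$\partial\tS$ of its universal cover carries three natural measures: the visual
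measure $\mu_\vis$, the Patterson--Sullivan measure $\mu_\PS$, and the harmonic
measure $\nu$, which is the exit distribution of Brownian motion. Up to
equivalence they do not depend on the base point. They agree when $g$ is locally
symmetric. Sullivan's conjecture, in the form also attributed to Katok and
Ledrappier (see~\cite{Yue,LS}), states that this is the only case in which $\nu$
is equivalent to one of the other two.

This paper concerns dimension~3. Call a closed geodesic \emph{loxodromic} if its
linearized Poincar\'e map has a nonreal eigenvalue. Any two negatively curved
metrics on $\Sigma$ define the same sphere at infinity, so Brownian motion may
be taken with respect to a second metric.

\begin{theo}\label{t:main}
Let $(\Sigma,g)$ be a compact connected 3-manifold of nonconstant negative
sectional curvature which has a loxodromic closed geodesic. Let $\nu$ be the
harmonic measure of any negatively curved metric $g'$ on $\Sigma$. Then $\nu$ is
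singular with respect to the visual measure of $g$, and with respect to the
Patterson--Sullivan measure of~$g$.
\end{theo}

For $g'=g$ this says that \emph{Sullivan's conjecture holds for every negatively
curved 3-manifold with a loxodromic closed geodesic}. By~\cite{Led90} it follows
that, in nonconstant curvature, the entropy of Brownian motion on such a manifold
is strictly less than the product of the linear drift and the topological
entropy. For $g'$ hyperbolic, the theorem says that $\mu_\vis$ and $\mu_\PS$ are
singular with respect to Lebesgue measure on $\partial\mathbb H^3$.

The hypothesis involves the metric only along one closed curve and places no
bound on the ratio of sectional curvatures. It is open in the $C^2$ topology. It
holds for hyperbolic metrics, because the invariant trace field of a cocompact
Kleinian group is not real. We have not been able to remove it,
see~\S\ref{s:question}.

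\subsection{Outline of the proof}

One step has an analogue in the work of Ceki\'c--Delarue--Dyatlov--Paternain~\cite{CDDP}.
They study a pairing between unstable and stable objects on a hyperbolic
3-manifold, namely resonant and coresonant forms. They describe these by data on
the sphere at infinity and use Poisson kernels to turn the pairing into a
bilinear expression in harmonic forms on the base, to which elliptic arguments
apply. We use an identity of the same kind in variable curvature, with single
leaves in place of resonant states.

A stable leaf and an unstable leaf are labeled by points
$\xi,\eta\in\partial\tS$. Their pairing $\mathcal K(\xi,\eta)$ is the density of
the Liouville measure, or of the Bowen--Margulis measure, with respect to a
product measure. If the conclusion of Theorem~\ref{t:main} fails, then
\begin{equation}\label{e:intro-id}
\mathcal K(\xi,\eta)=a(\xi)a'(\eta)\int_{\tS}
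\langle k_\eta\nabla k_\xi-k_\xi\nabla k_\eta,\nabla\chi\rangle .
\end{equation}
Here $k_\xi,k_\eta$ are Poisson kernels, $\chi$ is a cutoff separating $\xi$ from
$\eta$, and $a,a'$ are positive functions. Let $\gamma$ be the deck
transformation of the loxodromic geodesic. For large $\beta$ we ask how many
products of a function of $\xi$ and a function of $\eta$ are needed to
approximate $\mathcal K(\gamma^n\xi,\gamma^{-n}\eta)$ up to
$\mathcal O(e^{-\beta n})$. The two sides of~\eqref{e:intro-id} give incompatible
answers.

On the right-hand side, $C\beta^{5/2}$ products suffice (Theorem~\ref{t:upper}).
This comes from counting the eigenvalues of $\gamma$ on a space of harmonic
functions. The exponent does not depend on curvature bounds, because by
geometrization we can use cutoffs built from a hyperbolic metric.

On the left-hand side, at least $c\beta^3$ products are needed. The slopes of the
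two leaves are symmetric $2\times2$ matrices $A,B$. From $\mathcal K$ one can
extract $\det(I-AB)^{-1}$ in the visual case and $\tr((I-AB)^{-1})$ in the
Patterson--Sullivan case. Both kernels are nondegenerate in all three entries of
$A$ and $B$, which accounts for the exponent~3. To use this we must vary the
slope of a leaf while keeping a point on it fixed. This is impossible within a
foliation, but it is possible within the Zariski closure of the set of jets of
leaves. Indeed, Theorem~\ref{t:indep} shows that position and slope are
algebraically independent unless the curvature is constant. The main alternative
in its proof is a flow invariant conformal structure on the unstable bundle. This
is the extra symmetry of hyperbolic 3-manifolds which is responsible for the
additional resonant states in~\cite{CDDP}.

\subsection{A question}\label{s:question}

Theorem~\ref{t:main} falls short of the full conjecture in dimension~3. It leaves
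open the case when all eigenvalues of all linearized Poincar\'e maps are real. We
know no example of such a metric.

\begin{ques}
Does every compact negatively curved 3-manifold have a loxodromic closed
geodesic?
\end{ques}

The unstable bundle has no continuous line subbundle, since it restricts to
$T\mathbb S^2$ on each fiber of the sphere bundle. This suggests a positive
answer but does not prove it.

\subsection{Previous work}

For surfaces the conjecture is a theorem of Katok~\cite{Kat} and
Ledrappier~\cite{Led87,Led90}, whose proofs use uniformization.
Ledrappier--Shu~\cite{LS} list it as open in higher dimensions. The closest
results are the following.
\begin{itemize}
\item Yue~\cite{Yue} showed that horospheres have constant mean curvature if the
harmonic and visual measures are \emph{equal} at every base point.
Ledrappier~\cite{Led90} proved the analogue for Patterson--Sullivan measures.
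Local symmetry then follows from~\cite{FL,BFL,BCG}.
\item Ledrappier--Shu~\cite{LS} differentiated the linear drift and the entropy
of Brownian motion with respect to the metric, and found that locally symmetric
metrics are critical.
\item The comparison of $\mu_\vis$ with $\mu_\PS$ is Katok's entropy conjecture.
Humbert~\cite{Hum} proved it near real and complex hyperbolic metrics, and a
general proof is given in the preprint~\cite{OAI}. These works do not concern
harmonic measure and are not used here.
\item Kosenko--Tiozzo~\cite{KT} and Bogachev~\cite{Bog} proved singularity of
hitting measures for finitely supported random walks in constant curvature. The
first step in~\cite{Bog}, identifying the Na\"im and Liouville currents, is also
ours.
\end{itemize}
Two more ideas are borrowed. The eigenvalue count in~\S\ref{s:count} follows the
method of Colding--Minicozzi~\cite{CM} and Li~\cite{Li} for harmonic functions of
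polynomial growth. The principle that slopes of invariant bundles in normal form
coordinates are either polynomial or very irregular goes back to
Hurder--Katok~\cite{HK} and to the templates of Tsujii--Zhang~\cite{TZ} and
Eskin--Potrie--Zhang~\cite{EPZ}.

\subsection{Structure of the paper}

\begin{itemize}
\item \S\ref{s:prelim} describes the leaves near a loxodromic geodesic and
defines the pairings.
\item \S\ref{s:indep} proves algebraic independence of positions and slopes
(Theorem~\ref{t:indep}).
\item \S\ref{s:proof} deduces Theorem~\ref{t:main}, assuming the upper bound of
Theorem~\ref{t:upper}.
\item \S\ref{s:flux} proves the flux identity and Theorem~\ref{t:upper}.
\item Appendix~\ref{s:app} treats the two kernels on symmetric matrices.
\end{itemize}

\section{Leaves near a loxodromic geodesic}\label{s:prelim}

Throughout, $(\Sigma,g)$ is a compact connected negatively curved 3-manifold with
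a loxodromic closed geodesic. The Poincar\'e map of this geodesic has positive
determinant on the unstable space, so the geodesic lifts to the orientation
cover. We may therefore assume that $\Sigma$ is orientable. Write
$\Sigma=\Gamma\backslash\tS$ and fix a base point $o\in\tS$.

\subsection{The space of geodesics}

Let $\varphi_t$ be the geodesic flow on $M=S\Sigma$, with contact form $\alpha$,
unstable and stable bundles $E_u,E_s$, and topological entropy $h>0$. The space
$\mathscr G$ of oriented geodesics of $\tS$ is a 4-manifold with symplectic form
$d\alpha$. Denote by $(\xi,\eta)\in\mathscr G$ the geodesic going from $\eta$ to
$\xi$. Fixing $\xi$ gives the stable leaf $W^s(\xi)$, and fixing $\eta$ gives the
unstable leaf $W^u(\eta)$. These are smooth Lagrangian surfaces tangent to $E_s$
and $E_u$. They depend continuously on $\xi,\eta$ in the $C^\infty$ topology.

The Liouville measure $m_\vis$ on $\mathscr G$ is the symplectic volume. It is
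equivalent to $\mu_\vis\otimes\mu_\vis$. The Bowen--Margulis measure is
$$
dm_\PS=e^{2h(\xi|\eta)}\,d\mu_\PS(\xi)\,d\mu_\PS(\eta),
$$
where $(\xi|\eta)$ is the Gromov product based at $o$. Both measures are
$\Gamma$-invariant, ergodic, and of full support, see~\cite{Ano,Kai}.

\subsection{Normal form}

Let $c_0=(\xi_0,\eta_0)$ be a lift of the loxodromic geodesic, and let
$\gamma\in\Gamma$ translate it by its length $L$ towards $\xi_0$. Acting on
$\mathscr G$, the map $\gamma$ contracts $W^u(\eta_0)$ and expands $W^s(\xi_0)$.
In a suitable symplectic basis its differential at $c_0$ is
$$
D=\diag(e^{-\lambda}R,\ e^{\lambda}R),\qquad\lambda>0,
$$
where $R$ is a rotation of $\mathbb R^2$ which preserves no line.

\begin{lemm}\label{l:normal}
There are coordinates $(x,y)\in\mathbb R^2\times\mathbb R^2$ centered at $c_0$
such that $d\alpha=dy\wedge dx$ and
$$
\gamma=D\circ\exp(\partial_yH\cdot\partial_x-\partial_xH\cdot\partial_y),\qquad
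H\circ D=H,\qquad H(x,y)=\mathsf H(x\otimes y),
$$
where $\mathsf H$ is smooth, $\mathsf H(0)=0$, and $d\mathsf H(0)=0$.
\end{lemm}

\begin{proof}
Since $D$ is semisimple, the formal Birkhoff normal form gives such an expression
with a $D$-invariant power series $H$ starting in degree at least~3. Invariance
forces each monomial to have equal degrees in $x$ and $y$. Thus $H$ is a series
in the products $x_iy_j$ with no linear term, and it is invariant under $(R,R)$.
Realize it by a smooth function of $x\otimes y$ using Borel's lemma, and average
over the closure of the group generated by $(R,R)$. Finally, two $C^\infty$
symplectic germs with the same Taylor series at a hyperbolic fixed point are
conjugate by a $C^\infty$ symplectic germ. This is the symplectic Sternberg
theorem~\cite{BLW}.
\end{proof}

In these coordinates $W^u(\eta_0)=\{y=0\}$ and $W^s(\xi_0)=\{x=0\}$. Fix a small
$\delta>0$ so that the chart contains $\{|x|,|y|\le4\delta\}$.

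A \emph{stable datum} is a pair $\bF=(F,u)$ of smooth functions on
$\{|y|\le2\delta\}$ which vanish at~$0$ and satisfy $|\nabla F(0)|<\delta$ and
$\|F''\|<\frac12$. It represents the Lagrangian $\{x=\nabla F(y)\}$ with the
density $e^{u(y)}dy$, taken up to a constant factor. We call $p=\nabla F(0)$ its
\emph{position} and $A=F''(0)$ its \emph{slope}. The vector of Taylor
coefficients of $F,u$ at $0$ up to order $k$ is denoted by $j^k\bF$.
\emph{Unstable data} $\bG=(G,v)$ are defined in the same way, with $x$ and $y$
exchanged.

Let $U$ be the neighborhood of $\xi_0$ consisting of those $\xi$ for which
$W^s(\xi)$ contains a point $(p,0)$ with $|p|<\delta$. If $\delta$ is small, each
such leaf is locally a graph $\{x=\nabla F_\xi(y)\}$. The stable foliation is
absolutely continuous, and its conditional densities are smooth along the leaves
with continuous leafwise derivatives~\cite{Ano,LMM}. Thus
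\begin{equation}\label{e:cond}
dx\,dy=e^{u_\xi(y)}\,dy\,dp,
\end{equation}
where $\bF_\xi=(F_\xi,u_\xi)$ is a stable datum depending continuously on $\xi$
in $C^\infty$. Likewise we get unstable data $\bG_\eta=(G_\eta,v_\eta)$, with
positions $q$, for $\eta$ in a neighborhood $U'$ of $\eta_0$.

The next lemma describes the pushforward $\gamma^n\bF$. Since $\gamma$ preserves
the Liouville measure, $\gamma^n\bF_\xi=\bF_{\gamma^n\xi}$.

\begin{lemm}\label{l:expand}
Let $\bF$ range over a $C^\infty$-bounded set of stable data, and put
$\eps=e^{-n\lambda}$. For large $n$, the image of $\bF$ under $\gamma^n$
restricts to a stable datum $\gamma^n\bF=(F_n,u_n)$ with
$$
\nabla F_n(y)=\eps R^n\mathcal X(R^{-n}y;\eps,n\eps),\qquad
u_n(y)=\mathcal U(R^{-n}y;\eps,n\eps).
$$
The functions $\mathcal X(y;\eps,\tau)$ and $\mathcal U(y;\eps,\tau)$ are smooth
near $\eps=\tau=0$, uniformly in $\bF$, and $\mathcal U(y;0,0)=0$. Each of their
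Taylor coefficients in $(\eps,\tau)$ is a fixed polynomial in $y$ and a finite
jet of $\bF$. Moreover, uniformly in $y$,
\begin{equation}\label{e:two-terms}
\nabla F_n=\eps R^np+\mathcal O(n\eps^2),\qquad
F_n''=\eps^2R^n\big(A+nQ(p)\big)R^{-n}+\mathcal O(n^2\eps^3),
\end{equation}
where $Q$ is a fixed matrix of quadratic forms.
\end{lemm}

\begin{proof}
The function $H_\eps(X,Y)=\eps^{-2}\mathsf H(\eps X\otimes Y)$ is smooth in
$(\eps,X,Y)$, and its Taylor coefficients in $\eps$ are polynomials. We have
$H_0=\frac12Y\cdot Q(X)Y$ with $Q$ quadratic. Let $\Xi_{\eps,\tau}$ be the
Hamiltonian flow of $H_\eps$ at time $\tau$. The two factors of $\gamma$ in
Lemma~\ref{l:normal} commute. Hence for $|X|,|Y|\le3\delta$ and large $n$,
$$
\gamma^n(X,\eps Y)=(\eps R^nX',R^nY'),\qquad (X',Y')=\Xi_{\eps,n\eps}(X,Y),
$$
and the intermediate iterates stay in the chart.

Substitute $X=\nabla F(\eps Y)$ and regard $\eps,\tau$ as independent. At
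$\eps=\tau=0$ the map $Y\mapsto Y'$ is the identity, so it can be inverted.
Define $\mathcal X$ by $X'=\mathcal X(Y')$. Define $\mathcal U$, vanishing at
$Y'=0$, by requiring $e^{\mathcal U(Y')}dY'$ to be a constant multiple of
$e^{u(\eps Y)}dY$. The Taylor coefficients of the flow and of the inverse map are
computed recursively by differentiation and multiplication, so they are
polynomials. To first order,
$$
\mathcal X=p+\eps Ay+\tau Q(p)y+\mathcal O(\eps^2+\tau^2)
$$
in $C^1$ with respect to $y$. This gives~\eqref{e:two-terms}.
\end{proof}

The same statement holds for $\gamma^{-n}\bG$.

\subsection{The pairings}

The Lagrangians of a stable datum and an unstable datum meet at exactly one point
$(x,y)$, by the contraction principle. Evaluating at this point, put
\begin{equation}\label{e:kernels}
\mathcal K_\vis(\bF,\bG)=\frac{e^{u(y)+v(x)}}{\det(I-F''(y)G''(x))},\qquad
\mathcal K_\PS(\bF,\bG)=e^{-h(F(y)+G(x)-x\cdot y)}.
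\end{equation}

\begin{lemm}\label{l:densities}
There are positive functions $a,a'$ such that on $U\times U'$
$$
dm_\vis=\mathcal K_\vis(\bF_\xi,\bG_\eta)\,dp\,dq,\qquad
e^{2h(\xi|\eta)}=a(\xi)a'(\eta)\,\mathcal K_\PS(\bF_\xi,\bG_\eta).
$$
\end{lemm}

\noindent\textbf{Remark.} The second formula is the relation between cross ratio
and symplectic area found by Otal~\cite{Otal}.

\begin{proof}
1. Fix $\eta$ and put $y'=y-\nabla G_\eta(x)$. Then $dx\,dy=dx\,dy'$, and along
$W^s(\xi)$ we have $dy'=\det(I-F_\xi''G_\eta'')\,dy$. By~\eqref{e:cond},
$$
dx\,dy'=e^{u_\xi(y)}\det(I-F_\xi''G_\eta'')^{-1}\,dp\,dy'.
$$
The density on the right is continuous. Testing against functions which
concentrate on $\{y'=0\}$, we get
$dx=e^{u_\xi}\det(I-F_\xi''G_\eta'')^{-1}dp$ on $W^u(\eta)$. Insert this into the
unstable version of~\eqref{e:cond}, which reads $dm_\vis=e^{v_\eta(x)}dx\,dq$.

2. Choose a smooth local section $s$ of $S\tS\to\mathscr G$ with
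$s^*\alpha=y\cdot dx$. Let $\varphi_ts$ and $\varphi_{t'}s$ be the points of the
geodesic $(\xi,\eta)$ on the horospheres through $o$ centered at $\xi$ and at
$\eta$ respectively. Then $2(\xi|\eta)=t'-t$. The form $\alpha$ vanishes on
strong stable leaves, so $dt+y\cdot dx=0$ along $W^s(\xi)$. This gives
$t=F_\xi(y)-x\cdot y+c(\xi)$. In the same way $t'=-G_\eta(x)+c'(\eta)$.
\end{proof}

\begin{lemm}\label{l:poly}
Let $\mathcal K$ be one of the pairings~\eqref{e:kernels} and let $\beta>0$. There
are $k\ge2$ and polynomials $P_n$ of degree at most $k$ such that
$$
\mathcal K(\gamma^n\bF,\gamma^{-n}\bG)=P_n(j^k\bF,j^k\bG)+\mathcal O(e^{-\beta n})
\quad\text{as }n\to\infty,
$$
uniformly for $\bF,\bG$ in $C^\infty$-bounded sets.
\end{lemm}

\begin{proof}
In the formulas of Lemma~\ref{l:expand}, treat $\eps$, $\tau=n\eps$, and the
rotation $O=R^n$ as independent parameters. The intersection point solves
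equations of the form
$$
x=\eps O\mathcal X(O^{-1}y;\eps,\tau),\qquad
y=\eps O^{-1}\mathcal Y(Ox;\eps,\tau).
$$
It is smooth in $(\eps,\tau)$ and vanishes at $\eps=0$. Iterating the equations
shows that each of its Taylor coefficients is a polynomial in the jets of
$\bF,\bG$, of degree bounded independently of $O$. The same is then true for
$\mathcal K$, because at $\eps=\tau=0$ the exponents in~\eqref{e:kernels} vanish
and the determinant equals~1. Truncate the Taylor series at an order greater than
$\beta/\lambda$.
\end{proof}

\subsection{The Na\"im kernel}\label{s:naim}

Let $\mathsf G$ be the Green function of the Laplacian of $g'$ on $\tS$. We use
the following facts from~\cite{AS,Anc,Kai}. For $\xi\ne\eta$ the limits
$$
k_\xi(\bx)=\lim_{\by\to\xi}\frac{\mathsf G(\bx,\by)}{\mathsf G(o,\by)},\qquad
\Theta(\xi,\eta)=\lim_{\bx\to\xi,\ \by\to\eta}
\frac{\mathsf G(\bx,\by)}{\mathsf G(\bx,o)\mathsf G(o,\by)}
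$$
exist and are positive and continuous. The function $k_\xi$ is harmonic, and the
harmonic measure seen from $\bx$ is $k_\xi(\bx)\,d\nu(\xi)$. Ancona's inequality
states that
\begin{equation}\label{e:ancona}
\mathsf G(\bx,\by)\le C_r\,\mathsf G(\bx,o)\mathsf G(o,\by)
\end{equation}
if the segment from $\bx$ to $\by$ has length at least~1 and passes within
distance $r$ of $o$.

The definitions give, for $\theta\in\Gamma$,
\begin{equation}\label{e:equiv}
k_{\theta\xi}=\frac{k_\xi\circ\theta^{-1}}{k_\xi(\theta^{-1}o)},\qquad
\Theta(\theta\xi,\theta\eta)=
\frac{\Theta(\xi,\eta)}{k_\xi(\theta^{-1}o)\,k_\eta(\theta^{-1}o)}.
\end{equation}
Hence $\Theta\,\nu\otimes\nu$ is a $\Gamma$-invariant measure on $\mathscr G$.

\begin{lemm}\label{l:match}
Let $\bullet\in\{\vis,\PS\}$, and assume that $\nu$ and $\mu_\bullet$ are not
mutually singular. Then there are positive continuous functions $a,a'$ such that
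$$
\mathcal K_\bullet(\bF_\xi,\bG_\eta)=a(\xi)a'(\eta)\,\Theta(\xi,\eta)
\quad\text{for all }\xi\in U,\ \eta\in U'.
$$
\end{lemm}

\begin{proof}
Let $f\mu_\bullet\neq0$ be the absolutely continuous part of $\nu$. The part of
$\Theta\,\nu\otimes\nu$ which is absolutely continuous with respect to
$m_\bullet$ is $\Theta\,(f\mu_\bullet)\otimes(f\mu_\bullet)$. It is invariant and
nonzero, so by ergodicity it is a positive multiple of $m_\bullet$. By
Lemma~\ref{l:densities}, the positive continuous function
$\Phi=\mathcal K_\bullet/\Theta$ satisfies
$$
\Phi(\xi,\eta)\Phi(\xi',\eta')=\Phi(\xi,\eta')\Phi(\xi',\eta)
$$
almost everywhere, and hence everywhere. Take $\xi'=\xi_0$ and $\eta'=\eta_0$.
\end{proof}

\section{Algebraic independence of positions and slopes}\label{s:indep}

For $|p|<\delta$ let $A(p)$ be the slope of the stable leaf with position $p$. It
is a continuous function with values in symmetric $2\times2$ matrices. This
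section, which does not involve harmonic measure, proves the following statement.

\begin{theo}\label{t:indep}
Assume that $g$ does not have constant curvature. Then no nonzero polynomial $P$
satisfies $P(p,A(p))=0$ for all $p$ in a neighborhood of~$0$. The same holds for
the positions and slopes of unstable leaves.
\end{theo}

Reversing geodesics and replacing $\gamma$ by $\gamma^{-1}$ exchanges the two
assertions, so we only prove the first. We use two rigidity theorems.
\begin{itemize}
\item[(R1)] If for every closed geodesic the two eigenvalues of the Poincar\'e
map on $E_u$ have equal modulus, then $g$ has constant
curvature~\cite[Theorem~1.1]{But}.
\item[(R2)] If $E_u$ and $E_s$ are $C^\infty$, then $g$ is locally
symmetric~\cite{BFL,BCG}. In dimension~3 this means constant curvature.
\end{itemize}

\subsection{Linear relations}

A \emph{transition} at $x_0$ is an element $\theta\in\Gamma$ such that
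$\theta(x_0,0)=(0,y_0)$, where $|x_0|,|y_0|<\delta$. Denote by $J_\theta$ the
derivative at $x_0$ of the $x$-component of the map $x\mapsto\theta(x,0)$. It is
invertible. The element $\gamma$ is a transition at $0$, with
$J_\gamma=e^{-\lambda}R$.

Transitions exist at a dense set of points $x_0$. Indeed, $\Gamma\xi_0$ is dense
in $\partial\tS$. If $\theta\xi=\xi_0$, then $\gamma^{-j}\theta$ maps
$(\xi,\eta_0)$ to a point of $W^s(\xi_0)$ which tends to $c_0$ as $j\to\infty$.

Let $\mathcal N$ be the vector space of symmetric matrices $w$ for which
$\tr(wA(p))$ agrees with a quadratic form in $p$ on $\{|p|<\delta\}$.

\begin{lemm}\label{l:linear}
Let $\theta$ be a transition at $x_0$. Let $P$ be a smooth function with
$P(p,A(p))=0$ for $p$ near $x_0$, and let $w$ be its gradient in the second
variable at $(x_0,A(x_0))$. Then $J_\theta^{-T}wJ_\theta^{-1}\in\mathcal N$.
\end{lemm}

\begin{proof}
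1. We regard $P$ as a function on the bundle of Lagrangian planes over
$\{y=0\}$, and transport it by $\theta$ to the unstable leaf $\{y=\nabla G(x)\}$
through $(0,y_0)$. This gives a smooth function $\widetilde P(x,\sigma)$ near
$(0,0)$, where $\sigma$ stands for the plane $\{dx=\sigma\,dy\}$. It vanishes on
the tangent planes of stable leaves.

The Lagrangian planes transverse to $E_u$ form an affine space over $S^2E_u$, and
$d\theta$ respects this structure. Use $dx$ as coordinates on $E_u$. The plane
$\sigma$ then has the affine coordinate
$\sigma(I-G''\sigma)^{-1}=\sigma+\mathcal O(|\sigma|^2)$. Therefore the gradient
of $\widetilde P$ in $\sigma$ at the origin is
$\widetilde w=J_\theta^{-T}wJ_\theta^{-1}$.

2. Take $\xi\in U$ with position $p$. Evaluate $\widetilde P$ on the tangent
plane of $W^s(\gamma^n\xi)$, at the point where this leaf meets
$\{y=\nabla G(x)\}$, and use~\eqref{e:two-terms}. Let $n\to\infty$ along a
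sequence with $R^n\to I$. The terms of order $\eps$ give
$\partial_x\widetilde P(0,0)\cdot p=0$ for all $p$. Hence
$$
\widetilde P(x,\sigma)=\tr(\widetilde w\sigma)+Q_0(x)
+\mathcal O(|x|^3+|x||\sigma|+|\sigma|^2)
$$
for a quadratic form $Q_0$. Dividing by $\eps^2$ we obtain
$$
\tr\big(R^{-n}\widetilde wR^nA(p)\big)
=-Q_0(R^np)-n\tr\big(R^{-n}\widetilde wR^nQ(p)\big)+\mathcal O(n^2\eps).
$$
Thus $\tr(\widetilde wA(p))$ is a pointwise limit of quadratic forms, so it is
a quadratic form.
\end{proof}

For $w\in\mathcal N$ we may take $P$ to be $\tr(wA)$ minus a quadratic form in
$p$. This shows that
\begin{equation}\label{e:N-inv}
J_\theta^{-T}\mathcal NJ_\theta^{-1}=\mathcal N
\quad\text{for every transition }\theta.
\end{equation}

\subsection{Uniform bounds on a dense leaf}

Let $\rho_0\in M$ be tangent to the loxodromic geodesic. Let $W\subset M$ be its
strong unstable leaf and $W'\subset M$ its weak stable leaf. Both are dense in
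$M$. We identify $W$ with $W^u(\eta_0)$, so that $\varphi_L$ corresponds to
$\gamma^{-1}$. Distances and covariant derivatives on $W$ refer to the metric
induced from $M$. Call a section over $W$ \emph{uniformly smooth} if it and each
of its derivatives are bounded on $W$.

\begin{lemm}\label{l:uniform}
Let $s$ be a smooth section over $W$ of $S^2E_u$ or of
$S^2E_u^*\otimes|\wedge^2E_u|$, where $E_u^*$ is the dual of $E_u$. Assume that
\begin{enumerate}
\item $s-(\varphi_{2L})_*s$ is uniformly smooth;
\item for every $\kappa>0$, $s$ is bounded on some $\kappa$-dense subset of $W$.
\end{enumerate}
Then $s$ is uniformly smooth.
\end{lemm}

\begin{proof}
Let $L'$ be a multiple of $2L$ with $\|d\varphi_{-L'}|_{E_u}\|\le\frac12$. For
$\rho\in W$ let $N_k(\rho)$ be the $C^k$ norm of $s$ on the ball in $W$ of a
small fixed radius about $\rho$. By~(1) and the chain rule,
$$
N_k(\varphi_{L'}\rho)\le C\,2^{-k}N_k(\rho)+C_k\big(N_{k-1}(\rho)+1\big),
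$$
where $C$ does not depend on $k$. Fix any $k\geq 2$ with $C2^{-k}\le\frac14$. For
all small $\kappa,\kappa'>0$, interpolation and~(2) give
$$
N_{k-1}\le\kappa'N_k+C_{k,\kappa'}N_0,\qquad N_0\le2\kappa N_k+C_\kappa,
$$
uniformly on $W$. Choosing first $\kappa'$ and then $\kappa$, we get
$N_k(\varphi_{L'}\rho)\le\frac12N_k(\rho)+C'$. Every backward orbit of
$\varphi_{L'}$ in $W$ converges to $\rho_0$, and $N_k$ is bounded near $\rho_0$.
Hence $N_k\le2C'$ on $W$.
\end{proof}

\subsection{Proof of Theorem~\ref{t:indep}}

Suppose that a nonzero polynomial $P$ gives a relation on a neighborhood of $0$.
We show that the curvature is constant. Choose $P$ of least degree in $A$. This
degree is positive, and by minimality $\partial_AP(p,A(p))$ does not vanish
identically on the neighborhood. By continuity it is nonzero at a point where
a transition exists. Lemma~\ref{l:linear} then gives $\mathcal N\neq0$.

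\smallskip\noindent\textbf{Case 1: $\dim\mathcal N=3$.} Then $A(p)$ is smooth, so
by invariance $E_s$ is smooth along all of $W$. The vertical bundle $\mathbf V$
of $M\to\Sigma$ is a smooth Lagrangian subbundle of $\ker\alpha$ transverse to
$E_u$. Using the affine structure on such Lagrangians, put $s=E_s-\mathbf V$.
This is a continuous section of $S^2E_u$ over $M$, and
$$
s-(\varphi_{2L})_*s=(\varphi_{2L})_*\mathbf V-\mathbf V
$$
is uniformly smooth on $W$. By Lemma~\ref{l:uniform}, so is $s$. Since $W$ is
dense, the Arzel\`a--Ascoli theorem shows that $E_s$ is smooth along all strong
unstable leaves, with uniform bounds. It is always uniformly smooth along weak
stable leaves. A function which is uniformly smooth along two transverse
foliations with uniformly smooth leaves is $C^\infty$, by Journ\'e's
lemma~\cite{Jou}. So $E_s$ is $C^\infty$, and by time reversal so is $E_u$. Now
apply~(R2).

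\smallskip\noindent\textbf{Case 2: $\dim\mathcal N\in\{1,2\}$.} Either
$\mathcal N$ or its annihilator is a line of symmetric tensors.
By~\eqref{e:N-inv} this line is preserved by all $J_\theta$, in particular by
$R$. Its nonzero elements are nondegenerate, since a tensor of rank one would
determine an $R$-invariant line in $\mathbb R^2$. Taking the inverse in the
second case, we get a symmetric matrix $w_0$ with $|\det w_0|=1$ such that
\begin{equation}\label{e:w0}
|\det J_\theta|\,J_\theta^{-T}w_0J_\theta^{-1}=\pm w_0
\quad\text{for every transition }\theta.
\end{equation}

With $dx$ as coordinates on $E_u$, the matrix $w_0$ defines a section of
$\mathcal E=S^2E_u^*\otimes|\wedge^2E_u|$ over each coordinate plane. By
Lemma~\ref{l:normal}, along both planes $d\gamma$ acts on these coordinates as
$e^{-\lambda}R$. So both sections are $\gamma$-invariant up to sign. They extend
by invariance to a smooth section $\psi$ over $W$ with
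$(\varphi_{2L})_*\psi=\psi$, and to a section $\pm\psi'$ of $\mathcal E/\pm$ over
$W'$ which is continuous in the topology of that leaf. Up to powers of $\gamma$,
every point of $W\cap W'$ comes from a transition. Thus~\eqref{e:w0} gives
\begin{equation}\label{e:agree}
\psi=\pm\psi'\quad\text{on }W\cap W'.
\end{equation}
For each $\kappa>0$, some compact piece of $W'$ meets every unstable ball of
radius $\kappa$ in $M$. This follows from density of $W'$, transversality, and
compactness of $M$. So Lemma~\ref{l:uniform} applies, and $\psi$ is bounded and
Lipschitz on $W$.

Suppose that $w_0$ is definite. Since $\psi$ is bounded and has determinant~1,
the maps $d\varphi_{2nL}|_{E_u}$, $n\geq 0$, have uniformly bounded conformal
distortion at points of $W$. By density the same bound holds on $M$. Then~(R1)
shows that the curvature is constant.

Suppose that $w_0$ is indefinite. We claim that $\pm\psi$ extends continuously to
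$M$. Take $\rho\in M$ and $\kappa>0$, and let $\rho'\in W'$ lie in the unstable
ball of radius $\kappa$ about $\rho$. If $\rho_j\in W$ converge to $\rho$ in $M$,
then for large $j$ there are points of $W\cap W'$ within distance $2\kappa$ of
$\rho_j$ in $W$ which converge to $\rho'$ in $W'$. By~\eqref{e:agree}, all limit
points of $\pm\psi(\rho_j)$ lie within $C\kappa$ of $\pm\psi'(\rho')$. Since
$\kappa$ is arbitrary, the claim follows. The null directions of the extension
form a continuous field of pairs of distinct lines in $E_u$. Over a fiber of
$M\to\Sigma$ the bundle $E_u$ is isomorphic to $T\mathbb S^2$. The sphere is
simply connected, so we obtain a continuous line field on it. This is impossible,
and the proof is finished.\qed

\section{Proof of Theorem~\ref{t:main}}\label{s:proof}

A function of two variables has \emph{rank} at most $N$ if it is a sum of $N$
products of a function of the first variable and a function of the second. No
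regularity of the factors is required.

Assume that the curvature is not constant and that $\nu$ is not singular with
respect to $\mu_\bullet$, where $\bullet\in\{\vis,\PS\}$. Put
$\mathcal K=\mathcal K_\bullet$. Let $e^{C_0}$ bound the derivatives of
$\gamma^{\pm1}$ acting on the bundle of Lagrangian planes over
$\{|x|,|y|\le3\delta\}$. Fix an integer $m\ge1$ and put
$$
C_1=C_0+\lambda+1,\qquad r_n=e^{-C_1n},\qquad\beta=7C_1m.
$$
Let $k$ and $P_n$ be given by Lemma~\ref{l:poly}. The constants in
$\mathcal O(\cdot)$ below may depend on $m$, while $C_1$ does not. Shrink
$U,U'$ so that Theorem~\ref{t:upper} applies to their points.

\subsection{Virtual leaves}

Let $Z=\{j^k\bF_\xi\mid\xi\in U\}$, and let $\pi$ be the linear map which sends a
jet to its position and slope $(p,A)\in\mathbb R^5$. By Theorem~\ref{t:indep},
$\pi(Z)$ is Zariski dense. Hence the real Zariski closure of $Z$ has an
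irreducible component $V$ with $\pi(V)$ Zariski dense. The nonsingular points of
$V$ at which $\pi|_V$ is a submersion form a nonempty Zariski open subset of $V$.
Since $Z\cap V$ is Zariski dense in $V$, this subset contains a point
$j^k\bF_{\xi_*}$. Let $(p_*,A_*)$ be its image under $\pi$.

Choose a smooth local section of $\pi|_V$ through this point. Adding polynomials
to $\bF_{\xi_*}$, we get a smooth bounded family of stable data $\bF_{p,A}$,
defined for $(p,A)$ near $(p_*,A_*)$, with
$$
\bF_{p_*,A_*}=\bF_{\xi_*},\qquad j^k\bF_{p,A}\in V,\qquad\pi(j^k\bF_{p,A})=(p,A).
$$
We call these data \emph{virtual stable leaves}. In the same way we choose
$\eta_*\in U'$ and define virtual unstable leaves.

\begin{lemm}\label{l:virtual-rank}
As a function of virtual leaves $\bF$ and $\bG$, the pairing
$\mathcal K(\gamma^n\bF,\gamma^{-n}\bG)$ is uniformly within
$\mathcal O(e^{-\beta n})$ of a function of rank at most $C_*\beta^{5/2}$. Here
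$C_*$ is the constant of Theorem~\ref{t:upper}.
\end{lemm}

\begin{proof}
Choose finitely many $\xi_i\in U$ such that evaluation at the points
$j^k\bF_{\xi_i}$ gives coordinates on the space of restrictions to $Z$ of
polynomials of degree at most $k$. A polynomial which vanishes on $Z$ vanishes on
$V$. So there are bounded functions $c_i$ on the set of virtual stable leaves
such that
$$
P(j^k\bF)=\sum_ic_i(\bF)P(j^k\bF_{\xi_i})\quad\text{whenever }\deg P\le k.
$$
Choose $\eta_j$ and $c_j'$ similarly. Applying Lemma~\ref{l:poly} to both virtual
and actual leaves gives
$$
\mathcal K(\gamma^n\bF,\gamma^{-n}\bG)=\sum_{i,j}c_i(\bF)c_j'(\bG)\,
\mathcal K(\bF_{\gamma^n\xi_i},\bG_{\gamma^{-n}\eta_j})+\mathcal O(e^{-\beta n}).
$$
By Lemma~\ref{l:match}, the matrix on the right is obtained from
$\big(\Theta(\gamma^n\xi_i,\gamma^{-n}\eta_j)\big)_{i,j}$ by multiplying rows and
columns by bounded factors. It remains to apply Theorem~\ref{t:upper}.
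\end{proof}

Let $(x_n,y_n)$ be the coordinates of the geodesic
$(\gamma^n\xi_*,\gamma^{-n}\eta_*)$. Write $E_s=\{dx=A_n\,dy\}$ and
$E_u=\{dy=B_n\,dx\}$ at this point. By~\eqref{e:two-terms}, all of
$x_n,y_n,A_n,B_n$ tend to~$0$.

\begin{lemm}\label{l:prescribe}
Let $n$ be large, $|s|\le r_n$, and let $A$ be symmetric with
$\|A-A_n\|\le r_n$. Then there is a virtual stable leaf whose image
$\bF^{s,A}=(F,u)$ under $\gamma^n$ satisfies
$$
\nabla F(y_n)=x_n+s,\qquad F''(y_n)=A.
$$
Similarly, for $|s'|\le r_n$ and $\|B-B_n\|\le r_n$, there is a virtual unstable
leaf whose image $\bG^{s',B}=(G,v)$ under $\gamma^{-n}$ satisfies
$\nabla G(x_n)=y_n+s'$ and $G''(x_n)=B$.
\end{lemm}

\begin{proof}
The map $(p,A,y)\mapsto(\nabla F_{p,A}(y),F_{p,A}''(y),y)$ is the identity on
$\{y=0\}$, so it is a local diffeomorphism at $(p_*,A_*,0)$. Hence the tangent
planes of virtual stable leaves fill a neighborhood $\mathscr O$ of $E_s(p_*,0)$
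in the bundle of Lagrangian planes.

Consider the plane of slope $A$ at $(x_n+s,y_n)$. Its preimage under $\gamma^n$
is within $\mathcal O(e^{C_0n}r_n)=o(e^{-n\lambda})$ of the plane $E_s$ at
$(\xi_*,\gamma^{-2n}\eta_*)$. The latter point tends to $(p_*,0)$, and its
$y$-coordinate is $o(e^{-n\lambda})$. So for large $n$ the preimage lies in
$\mathscr O$, and it is tangent to the part of a virtual leaf used in
Lemma~\ref{l:expand}.
\end{proof}

\subsection{End of the proof}

Put
$$
\mathcal D_\vis(A,B)=\det(I-AB)^{-1},\qquad
\mathcal D_\PS(A,B)=\tr\big((I-AB)^{-1}\big).
$$
We claim that on the set $\{\|A-A_n\|\le r_n,\ \|B-B_n\|\le r_n\}$
\begin{equation}\label{e:claim}
\mathcal D_\bullet\ \text{ is within }\mathcal O(e^{-\beta n/3})
\text{ of a function of rank at most }2C_*\beta^{5/2}.
\end{equation}
Note that the data in Lemma~\ref{l:prescribe} are bounded in $C^\infty$ uniformly
in $n$, by Lemma~\ref{l:expand}.

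In the visual case take $s=s'=0$. The two Lagrangians then meet at $(x_n,y_n)$,
so
$$
\mathcal K_\vis(\bF^{0,A},\bG^{0,B})=e^{u(y_n)}e^{v(x_n)}\mathcal D_\vis(A,B).
$$
The first factor depends only on $A$, the second only on $B$, and both are
bounded below. Thus~\eqref{e:claim} follows from Lemma~\ref{l:virtual-rank}.

In the Patterson--Sullivan case let $t=e^{-\beta n/3}\le r_n$ and
$|s|,|s'|\le t$. The intersection point is the critical point of
$F(y)+G(x)-x\cdot y$. In the variables $\dot x=x-x_n$, $\dot y=y-y_n$, this
function equals
$$
S_0+s\cdot\dot y+s'\cdot\dot x+\tfrac12\dot y\cdot A\dot y
+\tfrac12\dot x\cdot B\dot x-\dot x\cdot\dot y
+\mathcal O(|\dot x|^3+|\dot y|^3),
$$
where $S_0=F(y_n)+G(x_n)-x_n\cdot y_n$. Solving for the critical point, which is
$\mathcal O(t)$, we find
$$
e^{hS_0}\mathcal K_\PS(\bF^{s,A},\bG^{s',B})
=1-h\,s'\cdot(I-AB)^{-1}s+Q_1(s)+Q_2(s')+\mathcal O(t^3),
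$$
where $Q_1,Q_2$ are quadratic forms depending on $A,B$. Denote the left-hand side
by $\mathcal M(s,s')$. With $e_1,e_2$ the standard basis,
$$
\mathcal D_\PS(A,B)=-\frac1{ht^2}\sum_{i=1}^2
\big(\mathcal M(te_i,te_i)-\mathcal M(te_i,0)-\mathcal M(0,te_i)
+\mathcal M(0,0)\big)+\mathcal O(t).
$$
The factor $e^{hS_0}$ is a bounded function of $(s,A)$ times a bounded function
of $(s',B)$. Taking a mixed difference does not increase rank. So
Lemma~\ref{l:virtual-rank} gives~\eqref{e:claim}, with error
$\mathcal O(t+t^{-2}e^{-\beta n})=\mathcal O(t)$.

Since $e^{-\beta n/3}=r_n^{7m/3}=o(r_n^{2m})$, Proposition~\ref{p:lower}
and~\eqref{e:claim} imply
$$
\binom{m+3}{3}\le2C_*(7C_1m)^{5/2}.
$$
The constants $C_*$ and $C_1$ do not depend on $m$, so this fails for large $m$.
This contradiction proves Theorem~\ref{t:main}.\qed

\section{The flux identity}\label{s:flux}

It remains to prove the upper bound used in Lemma~\ref{l:virtual-rank}. In this
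section harmonic functions, gradients, and integrals refer to the metric $g'$.

\begin{theo}\label{t:upper}
There are neighborhoods of $\xi_0$ and $\eta_0$ and a constant $C_*$ with the
following property. Let $\beta\ge1$, and let $\xi_i$ and $\eta_j$ be finitely
many points in these neighborhoods. Then as $n\to\infty$ the matrix
$\big(\Theta(\gamma^n\xi_i,\gamma^{-n}\eta_j)\big)_{i,j}$ is within
$\mathcal O(e^{-\beta n})$ of a matrix of rank at most $C_*\beta^{5/2}$.
\end{theo}

\subsection{Preliminary steps}

The manifold $\Sigma$ is aspherical and its fundamental group contains no
$\mathbb Z^2$. By Perelman's geometrization theorem~\cite{MT} it carries a
hyperbolic metric. Identify $\tS$ with the upper half-space, with height
coordinate $z$, so that $\xi_0=0$ and $\eta_0=\infty$. Then $\gamma$ is a linear
Euclidean similarity with some ratio $b\in(0,1)$. Since $\Sigma$ is compact, $g'$
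is comparable to the hyperbolic metric, and its covariant derivatives with
respect to that metric are bounded.

Let $\Omega_r=\{|\bx|<r,\ z>0\}$, where $|\cdot|$ is the Euclidean norm. For an
open set $\Omega$ let $\mathcal H(\Omega)$ be the Hilbert space of complex valued
harmonic functions in $L^2(\Omega)$.

The Laplacian on $\tS$ has a spectral gap $c_0'>0$. Let
$f\in\mathcal H(\Omega)$, and let $\chi$ be a smooth real function supported in
$\Omega$ with $\chi$ and $\nabla\chi$ bounded. Then
\begin{equation}\label{e:cacc}
c_0'\int|\chi f|^2\le\int|\nabla(\chi f)|^2\le\int|\nabla\chi|^2|f|^2.
\end{equation}
For compactly supported $\chi$ the second inequality is an equality, by
integration by parts. In general we multiply $\chi$ by compactly supported
cutoffs which tend to~1 and whose gradients tend to $0$ uniformly.

Fix a smooth function $\chi$ of $|\bx|$ which equals $1$ for $|\bx|\le\frac12$
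and $0$ for $|\bx|\ge\frac34$. Put $\Omega'=\{|\bx|>\frac14,\ z>0\}$ and
$$
\mathcal B(f,f')=\int\langle f\nabla f'-f'\nabla f,\nabla\chi\rangle .
$$
By~\eqref{e:cacc} this bilinear form is bounded on
$\mathcal H(\Omega_1)\times\mathcal H(\Omega')$. Together with
Lemma~\ref{l:match}, the next lemma gives the identity~\eqref{e:intro-id}.

\begin{lemm}\label{l:flux}
If $|\xi|<\frac14$ and $|\eta|>1$, then $k_\eta\in\mathcal H(\Omega_1)$,
$k_\xi\in\mathcal H(\Omega')$, and $\Theta(\xi,\eta)=\mathcal B(k_\eta,k_\xi)$.
\end{lemm}

\begin{proof}
Write $\mathsf G_\bx=\mathsf G(\bx,\cdot)$. By the spectral gap, $\mathsf G_\bx$
and its gradient are square integrable away from the pole. For $|\bx|<\frac14$
and $|\by|>1$, integration by parts gives
$$
\int\langle\nabla\mathsf G_\bx,\nabla(\chi\mathsf G_\by)\rangle=\mathsf G(\bx,\by),
\qquad
\int\langle\nabla\mathsf G_\by,\nabla(\chi\mathsf G_\bx)\rangle=0.
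$$
Subtracting, we get $\mathsf G(\bx,\by)=\mathcal B(\mathsf G_\by,\mathsf G_\bx)$.

For $\by$ near $\eta$, all segments from $\Omega_1$ to $\by$ pass within a fixed
distance of $o$. By~\eqref{e:ancona} and Harnack's inequality,
$$
\mathsf G_\by/\mathsf G(o,\by)\le C\min(1,\mathsf G_o)\quad\text{on }\Omega_1.
$$
Dominated convergence shows that $\mathsf G_\by/\mathsf G(o,\by)\to k_\eta$ in
$\mathcal H(\Omega_1)$ as $\by\to\eta$. In the same way
$\mathsf G_\bx/\mathsf G(\bx,o)\to k_\xi$ in $\mathcal H(\Omega')$ as
$\bx\to\xi$. The lemma follows.
\end{proof}

\subsection{Counting eigenvalues}\label{s:count}

\begin{lemm}\label{l:shell}
Let $\kappa>0$ be small and $b\le r\le1-\kappa$. The restriction map
$\mathcal H(\Omega_{r+\kappa})\to\mathcal H(\Omega_r)$ has norm at most $\frac12$
on a closed subspace of codimension at most $C\kappa^{-5/2}$, where $C$ does not
depend on $r,\kappa$.
\end{lemm}

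\begin{proof}
Let $\|f\|$ be the norm in $\mathcal H(\Omega_{r+\kappa})$. Apply~\eqref{e:cacc}
with a cutoff which passes from $1$ to $0$ in the shell
$\mathcal S=\{r\le|\bx|\le r+\kappa/2\}$. Its gradient has length
$\mathcal O(z/\kappa)$, so
\begin{equation}\label{e:shell}
\int_{\Omega_r}|f|^2\le C\kappa^{-2}\int_{\mathcal S}z^2|f|^2 .
\end{equation}
Fix $c\in(0,1)$, independent of $r$ and $\kappa$, so small that the region
$\{z\le c\kappa\}$ contributes at most $\frac18\|f\|^2$ to the right-hand side.

Cover the rest of $\mathcal S$ by $\mathcal O(\kappa^{-2})$ Euclidean balls
$\mathsf B$ centered in it, of radius $c\kappa/4$, whose doubles $2\mathsf B$
have bounded overlap. The doubles lie in $\Omega_{r+\kappa}$, and on each of them
$z$ varies by a factor of at most~3. After rescaling $2\mathsf B$ to unit size,
$f$ solves a uniformly elliptic equation with uniformly smooth coefficients. So
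in the rescaled variables
$\|f\|_{H^{12}(\mathsf B)}\le C\|f\|_{L^2(2\mathsf B)}$. In dimension~3, the
$N$-th singular value of the embedding of $H^{12}$ into $L^2$ on a ball is
$\mathcal O(N^{-4})$. Hence $\mathcal O(\kappa^{-1/2})$ linear conditions on $f$
ensure that
$$
\int_{\mathsf B}|f|^2\le\kappa^4\int_{2\mathsf B}|f|^2 .
$$
Impose these conditions for all the balls. Since $z\le1$ on $\mathcal S$, the
region $\{z>c\kappa\}$ then contributes at most
$C\kappa^2\|f\|^2\le\frac18\|f\|^2$ to~\eqref{e:shell}.
\end{proof}

Define the operator $T$ on $\mathcal H(\Omega_1)$ by $Tf=f\circ\gamma$.

\begin{lemm}\label{l:count}
The operator $T$ is compact. For $\beta\ge1$ it has at most $C\beta^{5/2}$
eigenvalues of modulus at least $e^{-\beta}$, counted with algebraic
multiplicity.
\end{lemm}

\begin{proof}
Since $\gamma$ is an isometry of $g'$ mapping $\Omega_1$ onto $\Omega_b$, the
operator $T$ is restriction to $\Omega_b$ followed by a unitary map. For large
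$J$, write this restriction as a product of $J$ restrictions as in
Lemma~\ref{l:shell}, with $\kappa=(1-b)/J$. Each factor has norm at most~1, and
has at most $N_J=CJ^{5/2}$ singular values greater than $\frac12$. In particular
$T$ has norm at most $2^{-J}$ on a subspace of finite codimension. As $J$ is
arbitrary, $T$ is compact.

Let $N$ be the number of eigenvalues in question. If $N\ge N_J$, then taking
exterior powers gives
$$
e^{-\beta N}\le\|\wedge^NT\|\le2^{-J(N-N_J)}.
$$
For $J\ge3\beta$ this implies $N\le2N_J$. Take $J$ comparable to $\beta$.
\end{proof}

\subsection{Proof of Theorem~\ref{t:upper}}

We use the neighborhoods $\{|\xi|<\frac14\}$ and $\{|\eta|>1\}$.
Apply~\eqref{e:equiv} with $\theta=\gamma^n$ to the pair
$(\xi,\gamma^{-2n}\eta)$. Together with Lemma~\ref{l:flux}, this gives
$$
\Theta(\gamma^n\xi,\gamma^{-n}\eta)=
\frac{\mathcal B(T^{2n}k_\eta,k_\xi)}{k_\xi(\gamma^{-n}o)\,k_\eta(\gamma^no)}.
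$$
By Harnack's inequality, for $n\ge1$ each factor in the denominator is at least
$e^{-C_2n}$, where $C_2$ depends only on $g'$, $\gamma$, and $o$. Let $\Pi$ be
the spectral projector of $T$ for the eigenvalues of modulus at least
$e^{-\beta-C_2}$. Then $\|T^{2n}(I-\Pi)\|=\mathcal O(e^{-2(\beta+C_2)n})$.
Replacing $T^{2n}$ by $T^{2n}\Pi$ therefore changes each entry of our matrix by
$\mathcal O(e^{-\beta n})$. By Lemma~\ref{l:count}, the new matrix has rank at
most $C(\beta+C_2)^{5/2}\le C_*\beta^{5/2}$.\qed

\appendix

\section{Two kernels on symmetric matrices}\label{s:app}

Here we prove the lower bound used at the end of~\S\ref{s:proof}. The variables
$A,B$ are real symmetric $2\times2$ matrices.

\begin{prop}\label{p:lower}
Let $\mathcal D(A,B)$ be $\det(I-AB)^{-1}$ or $\tr((I-AB)^{-1})$, and let
$m\ge1$. Assume that $A_n,B_n\to0$ and $r_n\to+0$, and that on the set
$\{\|A-A_n\|\le r_n,\ \|B-B_n\|\le r_n\}$ the function $\mathcal D$ is uniformly
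within $o(r_n^{2m})$ of a function of rank at most $N$. Then
$N\ge\binom{m+3}{3}$.
\end{prop}

\begin{proof}
1. We first show that the matrix
\begin{equation}\label{e:taylor}
\big(\partial_A^{\mathbf i}\partial_B^{\mathbf j}\mathcal D(0,0)\big)
_{|\mathbf i|,|\mathbf j|\le m},
\end{equation}
which has size $\binom{m+3}3$, is invertible. We use the expansion of
Faraut--Kor\'anyi~\cite[Theorem~3.8]{FK}. The space of polynomials in $A$ is a
direct sum of spaces $\mathcal P_{l_1,l_2}$, $l_1\ge l_2\ge0$, consisting of
homogeneous polynomials of degree $l_1+l_2$. Near the origin, for every
$\zeta\in\mathbb C$,
$$
\det(I-AB)^{-\zeta}=\sum_{l_1\ge l_2\ge0}
(\zeta)_{l_1}(\zeta-\tfrac12)_{l_2}\,K_{l_1,l_2}(A,B).
$$
Here $(\zeta)_l=\zeta(\zeta+1)\cdots(\zeta+l-1)$, and $K_{l_1,l_2}$ is the
reproducing kernel of $\mathcal P_{l_1,l_2}$ for an inner product independent of
$\zeta$.

It suffices to check that every $K_{l_1,l_2}$ occurs in $\mathcal D$ with nonzero
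coefficient. For the first kernel take $\zeta=1$. For the second, the constant
term is~$2$. Differentiating the expansion at $\zeta=0$ and using
$-\log\det(I-AB)=\sum_{l\ge1}l^{-1}\tr((AB)^l)$, we see that the other
coefficients are
$$
(l_1+l_2)\,(l_1-1)!\,(-\tfrac12)_{l_2}\neq0 .
$$

2. In~\eqref{e:taylor}, replace the derivatives by difference quotients based at
$(A_n,B_n)$, with step a small fixed multiple of $r_n$. The resulting matrices
converge to~\eqref{e:taylor}. Replacing $\mathcal D$ by its approximation changes
them by $o(1)$ and produces matrices of rank at most $N$. Hence~\eqref{e:taylor}
has rank at most $N$.
\end{proof}

\begin{thebibliography}{CDDP22}

\bibitem[Anc87]{Anc} A.~Ancona. Negatively curved manifolds, elliptic operators,
and the Martin boundary. \emph{Ann. of Math.}, 125:495--536, 1987.

\bibitem[AS85]{AS} M.~Anderson and R.~Schoen. Positive harmonic functions on
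complete manifolds of negative curvature. \emph{Ann. of Math.}, 121:429--461, 1985.

\bibitem[Ano67]{Ano} D.~Anosov. Geodesic flows on closed Riemannian manifolds of
negative curvature. \emph{Proc. Steklov Inst. Math.}, 90, 1967.

\bibitem[BLW96]{BLW} A.~Banyaga, R.~de~la Llave, and C.~E. Wayne. Cohomology
equations near hyperbolic points and geometric versions of Sternberg
linearization theorem. \emph{J. Geom. Anal.}, 6:613--649, 1996.

\bibitem[BFL92]{BFL} Y.~Benoist, P.~Foulon, and F.~Labourie. Flots d'Anosov \`a
distributions stable et instable diff\'erentiables. \emph{J. Amer. Math. Soc.},
5:33--74, 1992.

\bibitem[BCG95]{BCG} G.~Besson, G.~Courtois, and S.~Gallot. Entropies et
rigidit\'es des espaces localement sym\'etriques de courbure strictement
n\'egative. \emph{Geom. Funct. Anal.}, 5:731--799, 1995.

\bibitem[Bog26]{Bog} N.~Bogachev. Singularity of harmonic measures for hyperbolic
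lattices, 2026. arXiv:2609.40357.

\bibitem[But18]{But} C.~Butler. Rigidity of equality of Lyapunov exponents for
geodesic flows. \emph{J. Differential Geom.}, 109:39--79, 2018.

\bibitem[CDDP22]{CDDP} M.~Ceki\'c, B.~Delarue, S.~Dyatlov, and G.~P. Paternain.
The Ruelle zeta function at zero for nearly hyperbolic 3-manifolds.
\emph{Invent. Math.}, 229:303--394, 2022.

\bibitem[CM97]{CM} T.~Colding and W.~Minicozzi. Harmonic functions on manifolds.
\emph{Ann. of Math.}, 146:725--747, 1997.

\bibitem[EPZ23]{EPZ} A.~Eskin, R.~Potrie, and Z.~Zhang. Geometric properties of
partially hyperbolic measures and applications to measure rigidity. Preprint, 2023.

\bibitem[FK90]{FK} J.~Faraut and A.~Kor\'anyi. Function spaces and reproducing
kernels on bounded symmetric domains. \emph{J. Funct. Anal.}, 88:64--89, 1990.

\bibitem[FL92]{FL} P.~Foulon and F.~Labourie. Sur les vari\'et\'es compactes
asymptotiquement harmoniques. \emph{Invent. Math.}, 109:97--111, 1992.

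\bibitem[Hum24]{Hum} T.~Humbert. Katok's entropy conjecture near real and complex
hyperbolic metrics, 2024. arXiv:2409.11197.

\bibitem[HK90]{HK} S.~Hurder and A.~Katok. Differentiability, rigidity and
Godbillon--Vey classes for Anosov flows. \emph{Publ. Math. IH\'ES}, 72:5--61, 1990.

\bibitem[Jou88]{Jou} J.-L. Journ\'e. A regularity lemma for functions of several
variables. \emph{Rev. Mat. Iberoamericana}, 4:187--193, 1988.

\bibitem[Kai90]{Kai} V.~Kaimanovich. Invariant measures of the geodesic flow and
measures at infinity on negatively curved manifolds. \emph{Ann. Inst. H.
Poincar\'e Phys. Th\'eor.}, 53:361--393, 1990.

\bibitem[Kat88]{Kat} A.~Katok. Four applications of conformal equivalence to
geometry and dynamics. \emph{Ergodic Theory Dynam. Systems}, $8^*$:139--152, 1988.

\bibitem[KT26]{KT} P.~Kosenko and G.~Tiozzo. Singularity of harmonic measure for
finitely supported random walks, 2026. arXiv:2609.19115.

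\bibitem[Led87]{Led87} F.~Ledrappier. Propri\'et\'e de Poisson et courbure
n\'egative. \emph{C. R. Acad. Sci. Paris}, 305:191--194, 1987.

\bibitem[Led90]{Led90} F.~Ledrappier. Harmonic measures and Bowen--Margulis
measures. \emph{Israel J. Math.}, 71:275--287, 1990.

\bibitem[LS17]{LS} F.~Ledrappier and L.~Shu. The regularity of the linear drift
in negatively curved spaces, 2017. arXiv:1711.02859.

\bibitem[Li97]{Li} P.~Li. Harmonic sections of polynomial growth. \emph{Math. Res.
Lett.}, 4:35--44, 1997.

\bibitem[LMM86]{LMM} R.~de~la Llave, J.~M. Marco, and R.~Moriy\'on. Canonical
perturbation theory of Anosov systems and regularity results for the Liv\v sic
cohomology equation. \emph{Ann. of Math.}, 123:537--611, 1986.

\bibitem[MT14]{MT} J.~Morgan and G.~Tian. \emph{The geometrization conjecture}.
Clay Mathematics Monographs~5, American Mathematical Society, 2014.

\bibitem[Ope26]{OAI} OpenAI. Entropy equality and local symmetry in negative
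curvature. Preprint, 2026. \texttt{github.com/openai/math}.

\bibitem[Ota92]{Otal} J.-P. Otal. Sur la g\'eom\'etrie symplectique de l'espace
des g\'eod\'esiques d'une vari\'et\'e \`a courbure n\'egative. \emph{Rev. Mat.
Iberoamericana}, 8:441--456, 1992.

\bibitem[TZ23]{TZ} M.~Tsujii and Z.~Zhang. Smooth mixing Anosov flows in
dimension three are exponentially mixing. \emph{Ann. of Math.}, 197:65--158, 2023.

\bibitem[Yue91]{Yue} C.~Yue. \emph{Rigidity of three measure classes on the ideal
boundary of manifolds with negative curvature}. PhD thesis, California Institute
of Technology, 1991.

\end{thebibliography}

\end{document}
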